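\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}

\begin{document}

\title[Observability without the fractal uncertainty principle]{Schr\"odinger observability on hyperbolic surfaces without the fractal uncertainty principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of Jin's theorem that the Schr\"odinger equation on a compact hyperbolic surface is observable from every nonempty open set in every positive time. We also prove the high-frequency estimate of Dyatlov and Jin on which it rests. The argument uses neither the fractal uncertainty principle nor pseudodifferential operators. Its ingredients are the density of horocycles, two explicit integrals in the principal series of $\mathrm{PSL}_2(\R)$, and an easy case of Beurling's gap theorem, which we prove.
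\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a compact connected hyperbolic surface and $\Omega\subset M$ a nonempty open set. We write $\|\cdot\|$ for $L^2$ norms and $\|\cdot\|_U$ for the $L^2$ norm over a subset $U$.

\begin{thm}[Jin \cite{Jin}]\label{t:main}
For every $T>0$ there is $K=K(M,\Omega,T)$ such that
\begin{equation}\label{e:obs}
\|u_0\|^2\le K\int_0^T\|e^{it\Delta}u_0\|_\Omega^2\,dt\qquad\text{for all }u_0\in L^2(M).
\end{equation}
Consequently, for every $u_0\in L^2(M)$ there is $f\in L^2((0,T)\times\Omega)$ such that the solution of $(i\partial_t+\Delta)u=f1_{(0,T)\times\Omega}$, $u(0)=u_0$, satisfies $u(T)=0$.
\end{thm}

Fix an orthonormal basis $(e_j)$ of $L^2(M)$ with $-\Delta e_j=\lambda_je_j$. When $\lambda_j>\frac14$, put $s_j=(\lambda_j-\frac14)^{1/2}$. Let
\[
E(r,\varepsilon)=\operatorname{span}\{e_j:\lambda_j>\tfrac14,\ |s_j-r|\le\varepsilon\}.
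\]
The difficulty of Theorem \ref{t:main} lies in the following estimate, which is a form of \cite[Theorem 2]{DJ} for observation from an open subset of $M$.

\begin{thm}[Dyatlov--Jin]\label{t:cluster}
There are $c\in(0,1)$ and $r_0\ge3$, depending only on $M$ and $\Omega$, such that $\|u\|_\Omega\ge c\|u\|$ for all $r\ge r_0$ and $u\in E(r,c/\log r)$.
\end{thm}

\subsection*{Previous work}
Lebeau \cite{Leb} proved observability under the geometric control condition. Anantharaman and Rivi\`ere \cite{AR} proved it in negative curvature when the set of uncontrolled geodesics is thin. Jin deduced Theorem \ref{t:main} from \cite{DJ}.

The proof in \cite{DJ} uses two anisotropic pseudodifferential calculi based on \cite{DZ}, Egorov's theorem for logarithmic times, and a decomposition into long operator words. Fourier integral operators then reduce the key bound to the fractal uncertainty principle of Bourgain and Dyatlov \cite{BD}. That principle in turn uses the Beurling--Malliavin multiplier theorem and an induction on scales.

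Dyatlov, Jin and Nonnenmacher \cite{DJN} extended the results to Anosov surfaces. Recent extensions treat flat bundles and covers \cite{FGW} and rough potentials \cite{WZZ}; see also the survey \cite{Non}. All earlier proofs of Theorems \ref{t:main} and \ref{t:cluster} that I know of go through the fractal uncertainty principle.

\subsection*{What is new}
The statements are known. The contribution is a proof of Theorem \ref{t:cluster}, and hence of Theorem \ref{t:main} at full strength, that uses none of the machinery just listed and no result from those papers. The main point is that a \emph{qualitative} uniqueness theorem on the line is enough.

To a normalized $u\in E(r,o(1/\log r))$ we attach an isometry $W:L^2(\R)\to L^2(SM)$. Think of $f\mapsto Wf(y)$ as a distribution on $\R$ depending on $y\in SM$. If $u$ is small on $\Omega$, this distribution nearly vanishes on an interval of length comparable to $m$ at distance $O(m)$ from the origin, for each fixed $m$. Its Fourier transform nearly vanishes on one interval. No nonzero tempered distribution has all these gaps. By compactness, a finite number of gaps, independent of $r$, already gives a contradiction. So the errors only have to tend to zero, and no rate is needed.

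The method relies on constant curvature and gives no explicit constants. We do not reprove the phase-space version of Theorem \ref{t:cluster} from \cite{DJ}, which Theorem \ref{t:main} does not require.

\subsection*{Inputs and credit}
Besides textbook analysis, we use two classical facts.
\begin{itemize}
\item[(H)] On the unit tangent bundle of a compact connected oriented hyperbolic surface, every orbit of either horocycle flow is dense (Hedlund \cite{Hed}).
\item[(L)] If $F\not\equiv0$ is bounded and holomorphic in the upper or lower half-plane and continuous up to $\R$, then $\int_\R(1+x^2)^{-1}\log|F(x)|\,dx>-\infty$. This is a consequence of Jensen's inequality; see \cite[Chapter III]{Koo}.
\end{itemize}
The idea that the two horocycle flows produce holes in position and in frequency comes from \cite{DJ}. Lemma \ref{l:gap} is the dual form of a special case of Beurling's gap theorem \cite[Chapter VII]{Koo}. Lemma \ref{l:embed} is standard \cite{GGP}, and lifting eigenfunctions by representation theory is familiar from \cite{Zel,Lin,Rez}. The bound \eqref{e:point} is the Hilbert--Schmidt device used for automorphic functionals in \cite{BR}. Section \ref{s:time} follows the resolvent method of \cite{BZ,Mil}, the compactness argument of \cite{BLR}, and Lions's Hilbert uniqueness method.

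\subsection*{Conventions}
Both theorems descend from the orientation cover, so we assume that $M$ is oriented. Put $P_r=-\Delta-\frac14-r^2$. If $0<\varepsilon\le r$ and $e_j\notin E(r,\varepsilon)$, then $|\lambda_j-\frac14-r^2|\ge r\varepsilon$. So the orthogonal decomposition $w=w'+w''$ of $w\in H^2(M)$, with $w'\in E(r,\varepsilon)$, satisfies
\begin{equation}\label{e:far}
r\varepsilon\|w''\|\le\|P_rw''\|\le\|P_rw\|.
\end{equation}
On the line we write $\hat f(\xi)=\int e^{-ix\xi}f(x)\,dx$ and use the unitary operators
\[
\F f(x)=\pi^{-1/2}\hat f(2x),\qquad D_Rf(x)=R^{-1/2}f(x/R)\quad(R>0).
\]
An \emph{interval} $I$ or $J$ is always nonempty, bounded and open.

\section{A density lemma on the line}

\begin{lem}\label{l:gap}
Let $I,J$ be intervals and $S$ an infinite set of positive integers. The functions $D_m\varphi$, with $m\in S$ and $\varphi\in C_c^\infty(I)$, together with the functions $\F\psi$, with $\psi\in C_c^\infty(J)$, span a dense subspace of the Schwartz space $\mathcal S(\R)$.
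\end{lem}

\begin{proof}
Shrinking $I$, assume $0\notin\overline I$. By the Hahn--Banach theorem, it suffices to show that a tempered distribution $\Lambda$ is zero if it vanishes on $mI$ for all $m\in S$ and $\hat\Lambda$ vanishes on $2J$. After multiplying $\Lambda$ by a character, we may suppose that $\hat\Lambda=0$ on $(-2\delta,2\delta)$ for some $\delta>0$.

Let $\eta_\epsilon$ be a standard mollifier supported in $(-\epsilon,\epsilon)$, with $\epsilon<\delta$, and set $f=\hat\eta_\epsilon\cdot(\Lambda*\eta_\epsilon)$. This is a Schwartz function, and it tends to $\Lambda$ in distributions as $\epsilon\to0$. So we fix $\epsilon$ and prove that $f=0$. We have $\hat f=0$ on $[-\delta,\delta]$. Let $I'$ be the middle third of $I$ and $\nu=|I|/4$. For large $m\in S$ and all $x\in mI'$, the function $f$ vanishes near $[x-\nu m,x+\nu m]$.

Define
\[
F_\pm(z)=\pm\frac1{2\pi}\int_{\pm\xi>\delta}e^{iz\xi}\hat f(\xi)\,d\xi,\qquad\pm\operatorname{Im}z\ge0.
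\]
These functions are holomorphic in their open half-planes and continuous up to $\R$. They satisfy $|F_\pm(z)|\le Ae^{-\delta|\operatorname{Im}z|}$ for some $A>0$, and $F_+-F_-=f$ on $\R$. For $m,x$ as above, Morera's theorem glues them to one holomorphic function near the disc $|z-x|\le\nu m$. The logarithm of its modulus is subharmonic, so
\[
\log\frac A{|F_\pm(x)|}\ge\frac1{2\pi}\int_0^{2\pi}\delta\nu m|\sin\theta|\,d\theta=\frac{2\delta\nu m}\pi,\qquad x\in mI'.
\]
The interval $mI'$ has length $m|I|/3$, and $1+x^2\le Cm^2$ on it. Hence the integral of the nonnegative function $(1+x^2)^{-1}\log(A/|F_\pm(x)|)$ over $mI'$ is at least a positive constant independent of $m$. Infinitely many of these intervals are pairwise disjoint, so the integral over $\R$ diverges. By (L), $F_+$ and $F_-$ vanish identically. Thus $f=0$.
\end{proof}

Let $h_0,h_1,\dots$ be the orthonormal Hermite functions. The norm
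\[
\|f\|_*=\Big(\sum_{l\ge0}(l+1)^2|\langle f,h_l\rangle|^2\Big)^{1/2}=\tfrac12\|(-\partial_x^2+x^2+1)f\|
\]
is continuous on $\mathcal S(\R)$. Call a finite sequence of intervals $\alpha=(I_0,\dots,I_N)$ \emph{good} if there is a function
\begin{equation}\label{e:good}
f_\alpha=\F\varphi_0+\sum_{m=1}^ND_m\varphi_m,\quad\varphi_m\in C_c^\infty(I_m),\qquad\text{with}\quad\|h_0-f_\alpha\|_*<\tfrac14.
\end{equation}

\begin{cor}\label{c:finite}
Let $\mathcal I$ be a finite family of intervals. There is a finite set $\mathcal A$ of good sequences such that every infinite sequence $I_0,I_1,\dots$ in $\mathcal I$ begins with a member of $\mathcal A$.
\end{cor}

\begin{proof}
In any infinite sequence, some interval $I$ occurs infinitely often. Lemma \ref{l:gap}, with $J=I_0$ and $S=\{m\ge1:I_m=I\}$, shows that some initial segment is good. The sequences with a given initial segment form an open subset of the compact product space $\mathcal I^{\{0,1,\dots\}}$. Take a finite subcover.
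\end{proof}

\section{Averages over horocycle arcs}

Write $M=\Gamma\backslash\mathbb H$, where $\mathbb H$ is the upper half-plane and $\Gamma\subset G=\mathrm{PSL}_2(\R)$. The unit tangent bundle is $Y=\Gamma\backslash G$, with projection $p(\Gamma g)=\Gamma g\cdot i$. We identify a function $w$ on $M$ with $w\circ p$, and normalize the invariant measure on $Y$ so that this preserves $L^2$ norms. The group acts unitarily on $L^2(Y)$ by $\rho(g)F(y)=F(yg)$. Put
\[
a_R=\begin{pmatrix}R^{1/2}&0\\0&R^{-1/2}\end{pmatrix},\qquad
n_t^+=\begin{pmatrix}1&-t\\0&1\end{pmatrix},\qquad
n_t^-=\begin{pmatrix}1&0\\t&1\end{pmatrix}.
\]
Right multiplication by $a_R$ is the geodesic flow for time $\log R$, and $n_t^\pm$ give the two horocycle flows. In any representation, $X$ denotes the derivative of the action of $a_R$ at $R=1$. For a function $w$ on $M$, $Xw(y)$ is the derivative of $w$ at $p(y)$ in a unit direction. In particular $\|Xw\|\le\|\nabla w\|$.

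For $s>0$, the principal series representation $\pi_s$ is the unitary action of $G$ on $L^2(\R)$ given by
\[
\pi_s\begin{pmatrix}a&b\\c&d\end{pmatrix}f(x)=|a+cx|^{-1-2is}f\Big(\frac{b+dx}{a+cx}\Big).
\]
Thus $\pi_s(a_R)=R^{-is}D_R$ and $\pi_s(n_t^+)f(x)=f(x-t)$. The unit vector
\[
v_s(x)=\pi^{-1/2}(1+x^2)^{-1/2-is}
\]
is fixed by rotations.

\begin{lem}\label{l:embed}
For the indices $j$ with $\lambda_j>\frac14$, there are isometries $W_j:L^2(\R)\to L^2(Y)$ with mutually orthogonal ranges such that $W_jv_{s_j}=e_j$ and $W_j\pi_{s_j}(g)=\rho(g)W_j$.
\end{lem}

\begin{proof}
Let $s=s_j$. If $g\cdot i=t+iR$, then
\[
\pi_s(g)v_s(x)=\pi^{-1/2}\Big(\frac R{(x+t)^2+R^2}\Big)^{1/2+is},
\]
a power of the Poisson kernel. Hence $\langle\rho(g)e_j,e_k\rangle$ and $\delta_{jk}\langle\pi_s(g)v_s,v_s\rangle$, viewed as functions of $g\cdot i\in\mathbb H$, are both eigenfunctions of $-\Delta$ with eigenvalue $\frac14+s^2$. Both are radial about $i$ and equal $\delta_{jk}$ there. A smooth radial eigenfunction with a given eigenvalue is determined by its value at the centre, so they coincide.

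It follows that $\pi_s(g)v_s\mapsto\rho(g)e_j$ extends to an intertwining isometry on the closed span of $\pi_s(G)v_s$, and that different $j$ give orthogonal ranges. This span is all of $L^2(\R)$. Indeed, it contains the translates of $v_s$, and $\hat v_s(\xi)$ is a nonzero multiple of $|\xi|^{is}K_{is}(|\xi|)$, where $K_{is}$ is the Bessel function. So $\hat v_s\ne0$ almost everywhere.
\end{proof}

For $\varphi\in C_c^\infty(\R)$ and large $r$, define $B_\varphi^\pm:H^1(M)\to L^2(Y)$ by
\begin{equation}\label{e:B}
B_\varphi^\pm w(y)=r^{1/2}\int\varphi(t)\,(Lw)(yn_t^\pm)\,dt,\qquad L=\tfrac12\big(1+ir^{-1}X\big).
\end{equation}
This is an average of $w$ and its normal derivative over a horocycle arc. By Lemma \ref{l:embed},
\begin{equation}\label{e:Bej}
B_\varphi^\pm e_j=W_jb^\pm_{r,s_j},\qquad\text{where}\quad b^\pm_{r,s}=r^{1/2}\int\varphi(t)\,\pi_s(n_t^\pm)Lv_s\,dt.
\end{equation}
The next lemma says that one family of horocycles sees $\varphi$ and the other sees its Fourier transform.

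\begin{lem}\label{l:limits}
Fix $\varphi\in C_c^\infty(\R)$ and let $r\to\infty$. Then $\|b^\pm_{r,s}\|=O(1)$ uniformly for $|s-r|\le r^{1/2}$. Moreover, uniformly for $|s-r|\le1$,
\[
b^+_{r,s}\to e^{-i\pi/4}\varphi,\qquad D_rb^-_{r,s}\to\F\varphi\qquad\text{in }L^2(\R).
\]
\end{lem}

\begin{proof}
Put $k_s=(1+x^2)^{-1}v_s$. Since $Xv_s=-(\frac12+is)\frac{1-x^2}{1+x^2}v_s$, we have
\[
Lv_s=k_s+\frac{s-r-i/2}{2r}\cdot\frac{1-x^2}{1+x^2}\,v_s.
\]
Therefore
\[
b^\pm_{r,s}=(r/s)^{1/2}\beta_s^\pm+O_{L^2}\Big(\frac{1+|s-r|}{r^{1/2}}\Big),\qquad\beta_s^\pm=s^{1/2}\int\varphi(t)\,\pi_s(n_t^\pm)k_s\,dt.
\]
Here $r/s\to1$, and dilations are strongly continuous. So it suffices to prove that $\beta_s^+\to e^{-i\pi/4}\varphi$ and $D_s\beta_s^-\to\F\varphi$ in $L^2$ as $s\to\infty$.

\emph{The first limit.} We have $\beta_s^+=s^{1/2}\varphi*k_s$. The beta integral and Stirling's formula give
\[
s^{1/2}\hat k_s(0)=s^{1/2}\frac{\Gamma(1+is)}{\Gamma(\frac32+is)}\to e^{-i\pi/4}.
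\]
The function $k_s$ is even and $v_s'=-(1+2is)xk_s$. Integrating by parts,
\[
\hat k_s(\xi)-\hat k_s(0)=\frac1{1+2is}\int\partial_x\Big(\frac{\cos\xi x-1}x\Big)v_s(x)\,dx.
\]
By scaling, the derivative in this integral has $L^2$ norm $C|\xi|^{3/2}$. Hence
$s^{1/2}|\hat k_s(\xi)-\hat k_s(0)|\le Cs^{-1/2}|\xi|^{3/2}$, and Plancherel's theorem gives the first limit.

\emph{The second limit.} Write $z=x/s$ and $q=(1+tz)^2+z^2$. The definition of $\pi_s$ gives
\[
D_s\beta_s^-(x)=\pi^{-1/2}\int\varphi(t)(1+tz)^2q^{-3/2-is}\,dt.
\]
Since $1=((1+tz)-tz)^2\le(1+t^2)q$, the integrand is bounded by $|\varphi(t)|(1+t^2)^{1/2}$. For fixed $x$ and $t$ we have $q\to1$ and $s\log q\to2tx$. Thus $D_s\beta_s^-$ is uniformly bounded and tends to $\F\varphi$ pointwise. Next, $\partial_tq^{-1/2-is}=-(1+2is)z(1+tz)q^{-3/2-is}$, so for $x\ne0$
\[
D_s\beta_s^-(x)=\frac{\pi^{-1/2}}{(1+2is)z}\int\big((1+tz)\varphi'(t)+z\varphi(t)\big)q^{-1/2-is}\,dt.
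\]
Both $|1+tz|$ and $|z|$ are at most $q^{1/2}$, so this is $O(1/|x|)$ uniformly in $s$. Hence $|D_s\beta_s^-(x)|\le C\min(1,|x|^{-1})$, and dominated convergence gives the limit in $L^2$.
\end{proof}

\begin{cor}\label{c:bound}
For large $r$ and all $w\in H^2(M)$,
\[
\|B_\varphi^\pm w\|\le C_\varphi\big(\|w\|+r^{-1}\|P_rw\|\big).
\]
\end{cor}

\begin{proof}
Decompose $w=w'+w''$ orthogonally with $w'\in E(r,r^{1/2})$. By \eqref{e:Bej}, Lemma \ref{l:limits} and the orthogonality of the ranges of the $W_j$, we have $\|B_\varphi^\pm w'\|\le C\|w\|$. By \eqref{e:far}, $\|w''\|\le r^{-3/2}\|P_rw\|$, and so
\[
\|\nabla w''\|^2=\langle P_rw'',w''\rangle+(r^2+\tfrac14)\|w''\|^2\le3r^{-1}\|P_rw\|^2.
\]
The triangle inequality in \eqref{e:B} now gives
\[
\|B_\varphi^\pm w''\|\le Cr^{1/2}\big(\|w''\|+r^{-1}\|\nabla w''\|\big)\le Cr^{-1}\|P_rw\|.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{t:cluster}}

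Fix a real $\chi\in C_c^\infty(\Omega)$ equal to $1$ on a nonempty open set $\omega$. For an interval $I$, define the open sets
\[
U_I^\pm=\{y\in Y:\ p(yn_t^\pm)\in\omega\text{ for all }t\in\overline I\}.
\]
By (H), for each sign these sets cover $Y$ as $I$ varies. Since $Y$ is compact, there is a finite family $\mathcal I$ of intervals with
\begin{equation}\label{e:cover}
Y=\bigcup_{I\in\mathcal I}U_I^+=\bigcup_{I\in\mathcal I}U_I^-.
\end{equation}
Take $\mathcal A$ from Corollary \ref{c:finite}. For each $\alpha\in\mathcal A$ fix a function $f_\alpha$ and its decomposition \eqref{e:good}. These finitely many choices depend only on $M$ and $\Omega$.

Suppose the theorem is false. Then there is a sequence of triples $(r,\varepsilon,u)$ with
\[
r\to\infty,\qquad\varepsilon\log r\to0,\qquad u=\sum_jc_je_j\in E(r,\varepsilon),\qquad\|u\|=1,\qquad\|u\|_\Omega\to0.
\]
All limits below are along this sequence. By Lemma \ref{l:embed},
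\[
W=\sum_jc_jW_j:L^2(\R)\to L^2(Y)
\]
is an isometry. We will contradict $\|Wh_0\|=1$.

\medskip
\emph{Step 1: averages over arcs in $\omega$ are small.} Fix an interval $I$ and $\varphi\in C_c^\infty(I)$. We claim that
\begin{equation}\label{e:small}
\|B_\varphi^\pm u\|_{U_I^\pm}\to0.
\end{equation}
By \eqref{e:B}, $B_\varphi^\pm u=B_\varphi^\pm(\chi u)$ on $U_I^\pm$. Since $\|\chi u\|\to0$, Corollary \ref{c:bound} reduces the claim to $\|P_r(\chi u)\|=o(r)$. Now
\[
P_r(\chi u)=\chi P_ru-(\Delta\chi)u-2\nabla\chi\cdot\nabla u.
\]
The first two terms have norm $O(\varepsilon r+1)=o(r)$. For the third, put $\theta=|\nabla\chi|^2\in C_c^\infty(\Omega)$ and integrate by parts:
\[
\int\theta|\nabla u|^2=\frac12\int(\Delta\theta)|u|^2-\operatorname{Re}\int\theta\,\bar u\,\Delta u\le C\|u\|_\Omega\big(\|u\|+\|\Delta u\|\big)=o(r^2).
\]
This proves \eqref{e:small}.

\medskip
\emph{Step 2: transport by the geodesic flow.} By \eqref{e:Bej}, for every $R>0$ we have the exact identity
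\[
\rho(a_R)B_\varphi^\pm u=R^{-ir}\sum_jc_jW_j\big(R^{i(r-s_j)}D_Rb^\pm_{r,s_j}\big).
\]
For $1\le R\le r$, the phases satisfy $|R^{i(r-s_j)}-1|\le\varepsilon\log r\to0$. The $W_j$ have orthogonal ranges and $\sum|c_j|^2=1$. So Lemma \ref{l:limits} gives, for each fixed integer $m\ge1$,
\[
\rho(a_m)B_\varphi^+u=e^{-i\pi/4}m^{-ir}\,WD_m\varphi+o(1),\qquad
\rho(a_r)B_\varphi^-u=r^{-ir}\,W\F\varphi+o(1)
\]
in $L^2(Y)$. By \eqref{e:small} and the invariance of the measure,
\begin{equation}\label{e:holes}
\|WD_m\varphi\|_{U_I^+a_m^{-1}}\to0,\qquad\|W\F\varphi\|_{U_I^-a_r^{-1}}\to0.
\end{equation}

For $\alpha=(I_0,\dots,I_N)\in\mathcal A$, define the $r$-dependent set
\[
Y_\alpha=U_{I_0}^-a_r^{-1}\cap\bigcap_{m=1}^NU_{I_m}^+a_m^{-1}.
\]
Applying \eqref{e:holes} to each of the finitely many terms in \eqref{e:good}, we get
\begin{equation}\label{e:falpha}
\|Wf_\alpha\|_{Y_\alpha}\to0.
\end{equation}
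For every $r$, the sets $Y_\alpha$ cover $Y$. Indeed, given $y$, use \eqref{e:cover} to choose $I_0,I_1,\ldots\in\mathcal I$ with $ya_r\in U_{I_0}^-$ and $ya_m\in U_{I_m}^+$ for all $m\ge1$. This sequence begins with some $\alpha\in\mathcal A$, and then $y\in Y_\alpha$.

\medskip
\emph{Step 3: the contradiction.} Put $Q=\big(\sum_{l\ge0}(l+1)^{-2}|Wh_l|^2\big)^{1/2}$. Since $W$ is an isometry, $\|Q\|^2=\pi^2/6<4$. For each $f\in\mathcal S(\R)$, the Hermite expansion and the Cauchy--Schwarz inequality give
\begin{equation}\label{e:point}
|Wf|\le\|f\|_*\,Q\qquad\text{almost everywhere on }Y.
\end{equation}
Apply this to $f=h_0-f_\alpha$ on $Y_\alpha$. Since the $Y_\alpha$ cover $Y$,
\[
|Wh_0|\le\tfrac14Q+\sum_{\alpha\in\mathcal A}1_{Y_\alpha}|Wf_\alpha|\qquad\text{almost everywhere on }Y.
\]
The finite set $\mathcal A$ does not depend on $r$. Taking $L^2$ norms and using \eqref{e:falpha}, we obtain $1\le\frac12+o(1)$. This contradiction proves Theorem \ref{t:cluster}.\qed

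\section{Proof of Theorem \ref{t:main}}\label{s:time}

\emph{A resolvent estimate.} Let $r\ge r_0$ and $w\in H^2(M)$. Decompose $w=w'+w''$ orthogonally with $w'\in E(r,c/\log r)$. Theorem \ref{t:cluster} and \eqref{e:far} give
\[
\|w\|\le c^{-1}\|w\|_\Omega+(1+c^{-1})\|w''\|\le C\|w\|_\Omega+C\frac{\log r}r\|P_rw\|.
\]
With $\tau=r^2+\frac14$ and $\tau_0=r_0^2+\frac14$, this yields
\begin{equation}\label{e:res}
\|w\|^2-\kappa(\tau)\|(\Delta+\tau)w\|^2\le C\|w\|_\Omega^2\qquad(\tau\ge\tau_0),
\end{equation}
where $\kappa(\tau)=C\tau^{-1}\log^2\tau$ is bounded and tends to $0$.

\medskip
\emph{Observability up to finite rank.} Let $\mathcal G_T=\int_0^Te^{-it\Delta}1_\Omega e^{it\Delta}\,dt$. This is a bounded nonnegative operator, and the integral in \eqref{e:obs} equals $\langle\mathcal G_Tu_0,u_0\rangle$. Fix a nonzero $\psi\in C_c^\infty((0,T))$. For a finite sum $u_0=\sum c_je_j$, apply \eqref{e:res} to
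\[
w_\tau=\int e^{it\tau}\psi(t)e^{it\Delta}u_0\,dt=\sum_j\hat\psi(\lambda_j-\tau)c_je_j
\]
and integrate over $\tau\ge\tau_0$. Plancherel's theorem in $t$ gives
\[
\sum_j\mu(\lambda_j)|c_j|^2\le C\langle\mathcal G_Tu_0,u_0\rangle,\qquad
\mu(\lambda)=\int_{-\infty}^{\lambda-\tau_0}\big(1-\kappa(\lambda-\sigma)\sigma^2\big)|\hat\psi(\sigma)|^2\,d\sigma.
\]
The function $\mu$ is bounded, and $\mu(\lambda)\to\|\hat\psi\|^2>0$ as $\lambda\to\infty$ by dominated convergence. So for every $T>0$ there are a constant $C_T$ and a spectral projection $\Pi_T$ of finite rank such that
\begin{equation}\label{e:weak}
\|u_0\|^2\le C_T\big(\langle\mathcal G_Tu_0,u_0\rangle+\|\Pi_Tu_0\|^2\big).
\end{equation}
By density this holds for all $u_0\in L^2(M)$.

\medskip
\emph{Removing the finite-rank term.} Let
\[
N_T=\ker\mathcal G_T=\{u_0:\ e^{it\Delta}u_0=0\text{ on }\Omega\text{ for all }t\in[0,T]\}.
\]
These spaces decrease as $T$ increases, and they are finite-dimensional by \eqref{e:weak}. Since dimensions are integers, there are $0<t_1<t_2\le T$ with $N_{t_1}=N_{t_2}=:N$. For $0\le t\le t_2-t_1$ we have $e^{it\Delta}N_{t_2}\subset N_{t_1}$. Thus $e^{it\Delta}N=N$ for these $t$, and hence for all $t$. If $N\ne\{0\}$, this finite-dimensional invariant space contains an eigenfunction of $\Delta$, which vanishes on $\Omega$. That is impossible, because eigenfunctions are real analytic and $M$ is connected. So $N_T\subset N=\{0\}$.

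If \eqref{e:obs} failed, there would be unit vectors $u_n$ with $\langle\mathcal G_Tu_n,u_n\rangle\to0$, and hence $\mathcal G_Tu_n\to0$. A subsequence converges weakly. Its limit lies in $N_T$ and is therefore zero. Along this subsequence $\Pi_Tu_n\to0$, contradicting \eqref{e:weak}. This proves \eqref{e:obs}.

\medskip
\emph{Control.} By \eqref{e:obs}, $\mathcal G_T$ is invertible. Let $f$ be the restriction of $-ie^{it\Delta}\mathcal G_T^{-1}u_0$ to $(0,T)\times\Omega$. Duhamel's formula gives
\[
u(T)=e^{iT\Delta}\Big(u_0-i\int_0^Te^{-it\Delta}1_\Omega f(t)\,dt\Big)=e^{iT\Delta}\big(u_0-\mathcal G_T\mathcal G_T^{-1}u_0\big)=0.
\]
This completes the proof of Theorem \ref{t:main}.\qed

\end{document}
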